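\documentclass[12pt]{article}
\usepackage{amsfonts,amssymb,amsmath}
\newtheorem{thm}{Theorem}
\newtheorem{lm}{Lemma}
\newtheorem{pr}{Proposition}
\newtheorem{co}{Corollary}
\newtheorem{re}{Remark}
\def\R{{\mathbb R}}
\def\E{{\mathbb E}}
\def\calN{{\cal N}}
\def\calE{{\cal E}}
\def\calK{{\cal K}}
\def\e{\varepsilon}
\def\vol{\operatorname{vol}}
\def\conv{\operatorname{conv}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\pf}[1]{\medskip\noindent{\bf Proof of #1:} }
\def\endpf{\hfill\vrule height6pt width6pt depth0pt\medskip}

\begin{document}
\title{Subspaces of $\ell_\infty^N$ of superlogarithmic dimension\thanks{AMS subject classification: 46B07, 46B20, 52A23. Key words: the dichotomy problem, $\ell_\infty^n$, cotype, $M$-ellipsoids.}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every $n$-dimensional subspace of $\ell_\infty^N$ contains a $(1+\eta)$-isomorphic copy of $\ell_\infty^m$ with $m\ge c(\eta)\sqrt k/\log^2k$, where $k=n/\log N\ge2$. Thus $m$ tends to infinity as soon as $n/\log N$ does, which solves Pisier's dichotomy problem in the affirmative. An example shows that the estimate is optimal up to a factor $n^{o(1)}$ throughout the range $2n\le N\le e^n$. We also show that the cotype $q$ constant of the subspace is at least $ck^{1/q}/\log^2k$.
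\end{abstract}

\section{Introduction}

Every $n$-dimensional normed space $2$-embeds into $\ell_\infty^N$ with $N=5^n$. Pisier's dichotomy problem asks whether exponentially many coordinates are necessary for all finite dimensional subspaces of a Banach space which does not contain the spaces $\ell_\infty^m$ uniformly (see \cite{st}, and \cite{p3} for the formulation in terms of cotype). In finite dimensional terms: must an $n$-dimensional subspace $X$ of $\ell_\infty^N$ contain a good copy of $\ell_\infty^m$ with $m$ large, whenever
\[
k=\frac n{\log N}
\]
is large?

Maurey (see \cite{p1}) obtained the exponential bound under the stronger hypothesis that the dual space has non-trivial type. By the recent cotype--cotype theorem \cite{o}, this covers finite dimensional spaces $X$ for which both $X$ and $X^*$ have bounded cotype constants. A cotype dichotomy for translation invariant spaces was proved by Bourgain and Milman \cite{bm1}. For general subspaces of $\ell_\infty^N$, Bourgain \cite{b} found large copies of $\ell_\infty^m$ when $n>(\log N)^4$. Schechtman and Tomczak-Jaegermann \cite{st} found $(1+\eta)$-copies with
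\begin{equation}\label{eq:st}
m=c\eta^2\frac{\sqrt n}{\log N\log\log N},
\end{equation}
and suggested that $(\log N)^2$ might be the true threshold for $n$. We should point out that Maurey's argument, combined in a routine way with Pisier's bound on the $K$-convexity constant, shows that the cotype $q$ constant $C_q(X)$ is at least $ck^{1/q}/\log n$. We do not claim this observation as new. It goes below $(\log N)^2$, but says nothing when $k$ grows slowly compared with $\log n$.

We show that the threshold is $\log N$. Spaces are real, logarithms are natural, and $c,C,C_0,\dots$ are positive absolute constants.

\begin{thm}\label{thm:main}
Let $X$ be an $n$-dimensional subspace of $\ell_\infty^N$ with $k=n/\log N\ge2$, and let $0<\eta<1$. Then $X$ contains a subspace of distance at most $1+\eta$ from $\ell_\infty^m$ for every positive integer
\[
m\le c\eta^4\frac{\sqrt k}{\Lambda},\qquad\mbox{where}\quad
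\Lambda=\min\{\log^2k,\ \log n,\ \sqrt{\log N}\}.
\]
\end{thm}

If $X$ is $2$-isomorphic to a subspace of a space $Y$ which does not contain the $\ell_\infty^m$ uniformly, then $m$, and therefore $k$, is bounded in terms of $Y$. So the dichotomy holds.

\begin{co}\label{co:dich}
Let $Y$ be a Banach space. Either $Y$ contains the spaces $\ell_\infty^m$ uniformly, or there is $c(Y)>0$ such that, for all $n\ge2$, an $n$-dimensional subspace of $Y$ can $2$-embed into $\ell_\infty^N$ only if $N\ge e^{c(Y)n}$.
\end{co}

The method also gives Maurey's estimate under a cotype assumption alone, up to a logarithm of $k$. Here $C_q(X)$ is the least constant such that $(\sum\|x_i\|^q)^{1/q}\le C_q(X)(\E\|\sum\xi_ix_i\|^2)^{1/2}$ for all finite sequences in $X$, the $\xi_i$ being independent random signs.

\begin{thm}\label{thm:cotype}
For $X$ and $k$ as in Theorem \ref{thm:main} and all $2\le q<\infty$,
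\[
C_q(X)\ge c\,\frac{k^{1/q}}{\log^2k}.
\]
\end{thm}

For fixed $\eta$, Theorem \ref{thm:main} improves (\ref{eq:st}) in the whole range, since $\sqrt k/\Lambda\ge\sqrt n/\log N$. When $n$ is polylogarithmic in $N$ the gain is $(\log N)^{1/2-o(1)}$. We have not tried to optimize the power of $\eta$. For $n=N^\delta$, Bourgain's estimate \cite{b} is $m\ge c\eta^5\delta^2\sqrt n/\log(1/\delta)$. Ours is better when $\log N\ge\log^2n$. When $N$ is polynomial in $n$, his estimate, and that of Figiel and Johnson \cite{fj} for $N$ proportional to $n$, have the optimal order $\sqrt n$, which we miss by a logarithm.

The exponents in both theorems are sharp. In particular, we construct at the end of the paper, for all $2n\le N\le e^n$, a subspace in which every $2$-isomorphic copy of $\ell_\infty^m$ has $m\le\sqrt k\,e^{C\sqrt{\log n}}$.

The proofs in \cite{b} and \cite{st} select blocks from a fixed system of vectors. We use volume instead. If the unit ball $K$ has few facets, one of them cuts off a cap of fairly large measure. By concentration of measure, this cap is close to the opposite cap in a suitable Euclidean metric. It follows that there is a vector $x$ of norm almost one for which $(K+x)\cap(K-x)$, slightly enlarged, keeps a proportion $e^{-o(n)}$ of the volume of $K$. We then repeat the argument in this intersection. This short proof (Proposition \ref{pr:crude}) already gives $m\ge c(\eta)k^{1/4}$ and Corollary \ref{co:dich}. To reach the exponent $1/2$ we replace the volume by a smoothed version of it.

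\section{Proofs}

A {\em body} is a compact, convex, origin-symmetric subset of $\R^n$ with non-empty interior. For a body $M$ we write $M^\circ$ for its polar, $\|\cdot\|_M$ for its norm, and $X_M$ for the corresponding normed space. The least number of translates of $M$ covering $P$ is $\calN(P,M)$. The Euclidean norm is $|\cdot|$, and $G$ is a standard Gaussian vector in $\R^n$. For a finite non-empty symmetric set $T$ of functionals we put $\|z\|_T=\max_{y\in T}\ip zy$.

Vectors $x_1,\dots,x_m$ form an {\em $(\alpha,\beta)$-system} for a seminorm if $\|x_i\|\ge\alpha$ for all $i$ and $\|\sum\pm x_i\|\le\beta$ for all signs. In that case
\begin{equation}\label{eq:system}
(2\alpha-\beta)\max|t_i|\le\Big\|\sum t_ix_i\Big\|\le\beta\max|t_i|
\end{equation}
for all scalars $t_i$. The upper bound is convexity. The lower bound follows from it by writing $2t_ix_i=\sum_jt_jx_j+(t_ix_i-\sum_{j\ne i}t_jx_j)$.

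The work is done by two propositions.

\begin{pr}\label{pr:crude}
Let $K$ be a body, $T\subset K^\circ$ a finite symmetric set, $L\ge\log(4\#T)$, $0<\eta<1$ and $a>0$. Assume that
\[
\vol\{z\in K:\|z\|_T<a\}\le e^{-\eta n}\vol K.
\]
Then $X_K$ contains an $(a,1+\eta)$-system of length $m$ for every positive integer $m\le c\eta^2(n/L)^{1/4}$.
\end{pr}

If $\|\cdot\|_K=\|\cdot\|_T$, the assumption holds with $a=1-\eta$. Together with (\ref{eq:system}), this gives the bound $c(\eta)k^{1/4}$ mentioned above.

\begin{pr}\label{pr:fine}
Let $0<\eta<1$, $a>0$ and $w\ge1$. Let $B\subset\sqrt{\eta n}\,B_2^n$ be a body, $T\subset B^\circ$ a finite symmetric set with $\E\|G\|_T\le w$, and $L\ge\log(2\#T)$. Assume that
\[
\vol\{z\in B:\|z\|_T<a\}\le\tfrac12e^{-4\eta n}\vol B.
\]
Then $B$ contains an $(a,1+4\eta)$-system of length $m$ for $\|\cdot\|_T$, for every positive integer $m\le\eta^{3/2}\sqrt{n/L}/(7w)$.
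\end{pr}

We shall use the following known facts, for which \cite{p2} is a general reference.

\smallskip\noindent(A) By the Pr\'ekopa--Leindler inequality, marginals of log-concave functions are log-concave. Hence, if $\nu$ has an even log-concave density and $M$ is a body, then $\nu(M+x)\le\nu(M)$ for all $x$. In particular, $\vol(P\cap M)\ge\vol P/\calN(P,M)$ for any two bodies.

\smallskip\noindent(B) (Pisier's regular form of Milman's ellipsoid, \cite[Corollary 7.16]{p2}.) There is $C_0\ge1$ such that for every body $K$ there is an ellipsoid $\calE$ with
\[
\max\{\calN(K,t\calE),\ \calN(\calE,tK),\ \calN(K^\circ,t\calE^\circ)\}\le e^{C_0n/t}\quad\mbox{for all }t\ge1.
\]

\noindent(C) Let $\calK(X)$ be the $K$-convexity constant, that is, the norm of the Rademacher projection on $L_2(X)$. Pisier's estimate \cite[Chapter 2]{p2} is $\calK(X)\le C\log(2d(X,\ell_2^n))$, so $\calK(X)\le C\log n$ for $n\ge2$. If $X\subset\ell_\infty^N$ then also $\calK(X)\le C\sqrt{\log N}$, since $\calK(L_p)\le C\sqrt p$ for $p\ge2$ by Khinchine's inequality.

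\smallskip\noindent(D) (Figiel and Tomczak-Jaegermann \cite{ft}.) For every body $M$ one can choose the Euclidean structure so that $\E\|G\|_M\,\E\|G\|_{M^\circ}\le Cn\calK(X_M)$. In any Euclidean structure, Sudakov's inequality gives $\log\calN(M,rB_2^n)\le C(\E\|G\|_{M^\circ}/r)^2$.

\smallskip
We begin by deriving the theorems from the propositions. Identify $X\subset\ell_\infty^N$ with $\R^n$, let $K$ be its unit ball, and let $y_1,\dots,y_N$ be the coordinate functionals. Then $K^\circ=\conv\{\pm y_j\}$. The next lemma replaces the $K$-convexity constant of $X$ by one which does not depend on $n$.

\begin{lm}\label{lm:red}
Let $m\ge2$ be an integer and $0<\eta\le1/100$. At least one of the following holds.

\noindent{\rm(i)} $X$ contains a $(1,e^\eta)$-system of length $m$.

\noindent{\rm(ii)} There are bodies $M$ and $P\subset K\cap M$, a symmetric set $T_1\subset2M^\circ$ with $\#T_1\le2N$, and a seminorm $p$, such that
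\[
\big|\|z\|-\|z\|_{T_1}\big|\le p(z)\ \mbox{ on }\R^n,\qquad p\le\eta/m\ \mbox{ on }P,
\]
\[
\vol P\ge e^{-2\eta n}\vol K,\qquad
\calK(X_M)\le C\min\{\eta^{-1}\log^2(m/\eta),\ \calK(X)\}.
\]
\end{lm}

\pf{Lemma \ref{lm:red}} Put
\[
\theta=\eta/m,\qquad r=\lceil\eta^{-1}\log(2/\theta)\rceil,\qquad t=C_1\eta^{-8}m^{4r},
\]
with $C_1$ large. Then $\log t\le C\eta^{-1}\log^2(m/\eta)$. If $t\ge n$ or $\calK(X)\le\log t$, then by (C) we have (ii) with $P=M=K$, $T_1=\{\pm y_j\}$ and $p=0$. So assume that $t<n$ and $\log t<\calK(X)$.

Take $\calE$ from (B) and cover $K^\circ$ by at most $e^{C_0n/t}$ translates of $t\calE^\circ$. Assign each $y_j$ to a translate containing it, choose one representative among the functionals assigned to each translate, and let $y_j'$ be the representative of $y_j$. Set
\[
T_0=\{\pm y_j'\},\qquad T_1=\{\pm(y_j-y_j')\},\qquad p=\|\cdot\|_{T_0}.
\]
Then $|\|z\|-\|z\|_{T_1}|\le p(z)$, $T_1\subset2(K^\circ\cap t\calE^\circ)$, and $\log(4\#T_0)\le(C_0+3)n/t$. Let $P_0=\{z\in K:p(z)\le\theta\}$.

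Suppose first that $\vol P_0\le e^{-\eta n}\vol K$. If $C_1$ is large enough, Proposition \ref{pr:crude} applied to $T_0$ gives a $(\theta,2)$-system of length $m^r$ in $X$. We use the blocking argument of James \cite{j}. For $0\le j\le r$ divide the system into consecutive blocks of length $m^j$, and let $b_j$ be the minimum over these blocks of the largest norm of a signed sum of the block. Since $b_0\ge\theta$ and $b_r\le2$, there is $j$ with $b_{j+1}\le(2/\theta)^{1/r}b_j\le e^\eta b_j$. Take a block attaining $b_{j+1}$, and in each of its $m$ sub-blocks take a signed sum of largest norm. Dividing these $m$ vectors by $b_j$ gives (i).

Suppose now that $\vol P_0>e^{-\eta n}\vol K$. Put
\[
P=P_0\cap t\calE,\qquad M=\conv\big((K\cap t\calE)\cup t^{-1}\calE\big).
\]
By (A) and (B), $\vol P\ge e^{-C_0n/t}\vol P_0\ge e^{-2\eta n}\vol K$. Clearly $P\subset K\cap M$, and $M^\circ\supset K^\circ\cap t\calE^\circ$, so $T_1\subset2M^\circ$. Finally $t^{-1}\calE\subset M\subset t\calE$, so $\calK(X_M)\le C\log t$ by (C). This is (ii).
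\endpf

\pf{Theorem \ref{thm:main}} It suffices to treat $\eta\le1/100$ and to obtain the distance $1+50\eta$. Let $2\le m\le c\eta^4\sqrt k/\Lambda$. With $c$ small this forces $m/\eta\le k$ and $\eta n\ge1$. Apply Lemma \ref{lm:red}. In case (i) we are done by (\ref{eq:system}).

In case (ii) we have $\calK(X_M)\le C\Lambda/\eta$ by (C). Choose the Euclidean structure as in (D), and scale it so that $\E\|G\|_{M^\circ}=c_1\eta n$, with $c_1$ small enough that $\calN(M,\sqrt{\eta n}B_2^n)\le e^{\eta n}$. Then
\[
\E\|G\|_{T_1}\le2\E\|G\|_M\le w:=C\Lambda/\eta^2.
\]
Let $B=(1+\eta)^{-1}(P\cap\sqrt{\eta n}B_2^n)$. Then $B\subset P$, $\|\cdot\|_{T_1}\le1$ on $B$, and $\vol B\ge e^{-4\eta n}\vol K$ by (A). The set $\{z\in B:\|z\|_{T_1}<1-10\eta\}$ lies in $(1-9\eta)K$, so its volume is at most
\[
e^{-9\eta n}\vol K\le e^{-5\eta n}\vol B\le\tfrac12e^{-4\eta n}\vol B.
\]
Thus Proposition \ref{pr:fine} applies, with $a=1-10\eta$ and $L=3\log N$. It allows lengths up to a constant multiple of $\eta^{7/2}\sqrt k/\Lambda$, so we get a $(1-10\eta,1+4\eta)$-system $x_1,\dots,x_m\in B$ for $\|\cdot\|_{T_1}$. Since $p(x_i)\le\eta/m$, it is a $(1-11\eta,1+5\eta)$-system in $X$. By (\ref{eq:system}), the distance of its span from $\ell_\infty^m$ is at most $(1+5\eta)/(1-27\eta)\le1+50\eta$.
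\endpf

\pf{Theorem \ref{thm:cotype}} Apply Lemma \ref{lm:red} with $m=\lfloor k\rfloor$ and $\eta=1/100$. Case (i) gives $C_q(X)\ge m^{1/q}/2$. In case (ii) we follow Maurey's argument, with $P$ in place of the unit ball. Choose $u_1,\dots,u_m\in\{\pm y_j\}$ maximizing
\[
b=\frac1m\E\Big\|\sum\xi_iu_i\Big\|_{P^\circ}.
\]
Each $u\in K^\circ$ is the mean of a random vector with values in $\{\pm y_j\}$. By symmetrization, the average of $m$ independent copies has expected $\|\cdot\|_{P^\circ}$-distance at most $2b$ from $u$. Hence
\[
\calN(K^\circ,2bP^\circ)\le(2N)^m\le e^{2n}.
\]
The Santal\'o inequality and its reverse \cite{bm2} give $\vol P\vol P^\circ\le C^n\vol K\vol K^\circ$, so $\vol P^\circ\le(eC)^n\vol K^\circ$. Comparing volumes yields $b\ge c$.

For each choice of signs $\xi$ take $f(\xi)\in P$ norming $\sum\xi_iu_i$, and put $x_i=\E\xi_if(\xi)\in P$. Then $\sum\|x_i\|\ge\sum\ip{x_i}{u_i}=bm$, so $(\sum\|x_i\|^q)^{1/q}\ge cm^{1/q}$. On the other hand, $\|\sum\xi_ix_i\|\le2\|\sum\xi_ix_i\|_M+\eta$, and $\sum\xi_ix_i$ is the Rademacher projection of a function with values in $M$. Therefore
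\[
\Big(\E\Big\|\sum\xi_ix_i\Big\|^2\Big)^{1/2}\le2\calK(X_M)+\eta\le C\log^2k,
\]
and the theorem follows.
\endpf

It remains to prove the two propositions.

\pf{Proposition \ref{pr:crude}} Choose coordinates in which the ellipsoid in (B) is $B_2^n$. Put
\[
R=\frac{10C_0}\eta,\qquad\lambda=\frac{\eta n}{10R^2},\qquad d\nu=e^{-\lambda|z|^2}dz.
\]
By (A) and (B), $\vol(K\cap RB_2^n)\ge e^{-\eta n/10}\vol K$, and so $\nu(K)\ge e^{-\eta n/5}\vol K$. Put also
\[
\e=\frac\eta{10m},\qquad\rho=2\sqrt{L/\lambda},\qquad\Delta=L+\frac{2C_0n\rho}\e.
\]
Then $m\Delta=mL+C\eta^{-5/2}m^2\sqrt{nL}\le\eta n/5$ if the constant $c$ in the statement is small. In particular $\e\ge2\rho$ and $\eta n\ge2$.

Starting with $K_0=K$, we construct bodies $K_i$ and vectors $x_i$, $1\le i\le m$, such that $\|x_i\|_K\ge a$ and
\begin{equation}\label{eq:ind}
\nu(K_i)\ge e^{-i\Delta}\nu(K),\qquad K_i+\sum_{j\le i}\pm x_j\subset(1+i\e)K\ \mbox{ for all signs}.
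\end{equation}
Since $0\in K_m$, this will prove the proposition.

Assume (\ref{eq:ind}) for some $i<m$, and let $\mu=\nu(\,\cdot\,|K_i)$. We have $\nu(K_i)\ge e^{-2\eta n/5}\vol K$ and $K_i\subset(1+\eta/10)K$. The hypothesis on $T$ therefore gives
\[
\mu(\|z\|_T<a)\le e^{2\eta n/5}e^{\eta n/10}e^{-\eta n}\le1/2.
\]
Hence for some $y\in T$ the cap $H=\{z\in K_i:\ip zy\ge a\}$ satisfies $\mu(H)=\mu(-H)\ge2e^{-L}$.

If $H_1,H_2\subset K_i$ are at Euclidean distance at least $\rho$, then
\[
\mu(H_1)\mu(H_2)\le e^{-\lambda\rho^2/2}=e^{-2L}.
\]
This is Gaussian concentration in the form given by Maurey \cite{m}. It follows from the Pr\'ekopa--Leindler inequality, the convexity of $K_i$, and the identity $|\frac{u+v}2|^2=\frac{|u|^2+|v|^2}2-\frac{|u-v|^2}4$. Taking $H_2=-H$, we see that the points of $H$ within distance $\rho$ of $-H$ have measure at least $e^{-L}$. For such a point $u$ let $v(u)$ be the nearest point of $-H$.

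By (B), $\rho B_2^n$ is covered by $e^{2C_0n\rho/\e}$ translates of $\frac\e2K$. So there is a set $H'\subset H$ with $\mu(H')\ge e^{-\Delta}$ on which $u-v(u)$ stays in one translate. Fix $u_0\in H'$ and put
\[
x_{i+1}=\tfrac12(u_0-v(u_0)),\qquad K_{i+1}=\{z:z\pm x_{i+1}\in K_i+\e K\}.
\]
Then $\|x_{i+1}\|_K\ge\ip{x_{i+1}}y\ge a$, and the inclusion in (\ref{eq:ind}) holds for $i+1$. For $u\in H'$ we have $u\in K_i$ and $u-2x_{i+1}\in v(u)+\e K\subset K_i+\e K$. Thus $H'\subset K_{i+1}+x_{i+1}$, and by (A)
\[
\nu(K_{i+1})\ge\nu(K_{i+1}+x_{i+1})\ge\nu(H')\ge e^{-\Delta}\nu(K_i).
\]
This completes the induction.
\endpf

The second proposition needs four more standard facts. We write $h$ for differential entropy.

\smallskip\noindent(E) (Gibbs' principle.) If $\phi$ is bounded on $B$ and $Z\in B$ has a density, then $-\log\int_Be^{-\phi}\le\E\phi(Z)-h(Z)$. If $\mu$ is the probability on $B$ with density proportional to $e^{-\phi}$ and $Z$ has law $\mu(\,\cdot\,|H)$, the difference between the two sides is $\log(1/\mu(H))$.

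\smallskip\noindent(F) (McCann \cite{mc}.) Let $U,U'$ have bounded, compactly supported densities, and be coupled so as to minimize $\E|U-U'|^2$. Then $(U+U')/2$ has a density, and its entropy is at least $(h(U)+h(U'))/2$.

\smallskip\noindent(G) (Capacity of the Gaussian channel \cite{ct}.) If $G'$ is a standard Gaussian vector independent of $(Z,D)$, then
\[
h(Z)-h(Z\,|\,D+\sigma G')\le\frac n2\log\Big(1+\frac{\E|D|^2}{n\sigma^2}\Big)\le\frac{\E|D|^2}{2\sigma^2}.
\]

\noindent(H) (Brascamp and Lieb \cite{bl}.) If a probability $\mu$ has an even log-concave density with respect to the centered Gaussian measure with covariance $A$, then $\int\ip vz^2d\mu(z)\le\ip{Av}v$ for all $v$.

\pf{Proposition \ref{pr:fine}} Normalize Lebesgue measure so that $\vol B=1$, and compute entropies with this normalization. Since $m\ge1$, we have $L\le n$. Put
\[
\e=\eta/w,\qquad\kappa=\eta/(2w^2),\qquad\gamma=w\sqrt{2nL/\eta}.
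\]

{\em The potential.} Let $T_+=T\cup\{0\}$. For $S:T_+\to\R$ define
\[
V_S(z)=n\,\E\max_{y\in T_+}\big(\ip{z+\e G}y+S(y)\big).
\]
This is jointly convex in $(S,z)$. The maximum is almost surely attained at a single point, so $V_S(z)$ is differentiable in $S$, and its derivative with respect to $S(y)$ is $n$ times the probability that $y$ is the maximizer. For a symmetric matrix $A$ with $0<A\le I$ put $\hat A(y)=\ip{Ay}y$, $Q_A(z)=\frac12\ip{A^{-1}z}z$, and
\[
F(S,A)=-\log\int_B\exp\big(-V_{S+\kappa\hat A}(z)-Q_A(z)\big)\,dz,\qquad
\Phi(S)=\min_AF(S,A).
\]
The minimum is attained, because $F(S,A)\to\infty$ when the least eigenvalue of $A$ tends to $0$. By (A), $F(S,A)$ is convex in $S$.

Call $S$ {\em admissible} if it is even and $S(0)=1$. For such $S$ the function $V_{S+\kappa\hat A}$ is even, and comparing $y$ with $-y$ gives
\begin{equation}\label{eq:lower}
V_{S+\kappa\hat A}\ge n\max S\ge n,\qquad\mbox{hence}\quad\Phi(S)\ge n\max S.
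\end{equation}
Let $S_0$ be $1$ at the origin and $0$ elsewhere. For $y\in T$ we have $|y|^2=\frac\pi2(\E|\ip Gy|)^2\le2w^2$. So on $B$ we have $V_{S_0+\kappa\hat I}\le(1+2\eta)n$ and $Q_I\le\eta n$. Thus $\Phi(S_0)\le(1+3\eta)n$.

\smallskip
{\em Claim. If $S$ is admissible and $\Phi(S)\le(1+4\eta)n$, there is $x\in B$ with $\|x\|_T\ge a$ such that, for $s(y)=|\ip xy|$,}
\[
\Phi(S+s)\le\Phi(S)+2L+3\gamma.
\]

Since $m(2L+3\gamma)\le7mw\sqrt{nL/\eta}\le\eta n$, the claim can be applied $m$ times, starting from $S_0$. By (\ref{eq:lower}), the resulting vectors satisfy $\sum_i|\ip{x_i}y|\le1+4\eta$ for all $y\in T$, as required.

To prove the claim, fix a minimizing $A$ and write
\[
S'=S+\kappa\hat A,\qquad V=V_{S'},\qquad Q=Q_A,\qquad\Phi=\Phi(S).
\]
Let $\mu$ be the probability on $B$ with density $e^{\Phi-V-Q}$.

\smallskip
{\em Step 1: the choice of $x$.} By (\ref{eq:lower}) the density of $\mu$ is at most $e^{4\eta n}$, so $\mu(\|z\|_T\ge a)\ge1/2$. Hence for some $y_*\in T$ the cap $H=\{z\in B:\ip z{y_*}\ge a\}$ has $\mu(H)\ge e^{-L}$. Let $U$ and $U'$ have laws $\mu(\,\cdot\,|H)$ and $\mu(\,\cdot\,|-H)$, coupled as in (F). Put
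\[
Z=\tfrac12(U+U'),\qquad D=\tfrac12(U-U'),\qquad x=\E D=\E U.
\]
Then $x\in H$, so $x\in B$ and $\|x\|_T\ge a$.

By (E), $\E(V+Q)(U)-h(U)\le\Phi+L$, and likewise for $U'$. Average these two inequalities, and use (F) and the identity $Q(Z)+Q(D)=\frac12(Q(U)+Q(U'))$. This gives
\begin{equation}\label{eq:mid}
\E\Big[\frac{V(U)+V(U')}2+Q(Z)\Big]-h(Z)\le\Phi+L-\E Q(D).
\end{equation}
By the convexity of $V$ and (E), the left side is at least $\Phi$. We thus recover the transportation inequality $\E Q(D)\le L$ (compare \cite{t2}). Since $Q$ is convex and $A\le I$,
\begin{equation}\label{eq:small}
\ip{A^{-1}x}x\le2L,\qquad\E|D|^2\le2L.
\end{equation}

{\em Step 2: adding $x$ with a random sign.} Define
\[
\Psi(u)=-\log\int_B\exp\Big(-\frac{V(z+u)+V(z-u)}2-Q(z)\Big)dz,
\]
a convex function by (A). Let $\tilde D=D+\sigma G'$, with $G'$ a standard Gaussian vector independent of $(U,U')$. Then $\E\tilde D=x$, $Z+\tilde D=U+\sigma G'$ and $Z-\tilde D=U'-\sigma G'$. Apply Jensen's inequality, and then (E) to the conditional law of $Z$ given $\tilde D$:
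\[
\Psi(x)\le\E\Psi(\tilde D)\le\E\Big[\frac{V(U+\sigma G')+V(U'-\sigma G')}2+Q(Z)\Big]-h(Z\,|\,\tilde D).
\]
Averaging $V(u+\sigma G')$ over $G'$ amounts to replacing $\e$ by $\sqrt{\e^2+\sigma^2}$ in the definition of $V$. Hence, for every $u$,
\[
\E V(u+\sigma G')\le V(u)+nw\big(\sqrt{\e^2+\sigma^2}-\e\big)\le V(u)+\frac{nw^2\sigma^2}{2\eta}.
\]
Together with (G), (\ref{eq:mid}) and (\ref{eq:small}), this yields
\begin{equation}\label{eq:avg}
\Psi(x)\le\Phi+L+\frac L{\sigma^2}+\frac{nw^2\sigma^2}{2\eta}=\Phi+L+\gamma,
\end{equation}
where we took $\sigma^2=w^{-1}\sqrt{2\eta L/n}$.

\smallskip
{\em Step 3: subtracting $s$.} Let $z$ have law $\mu$, independently of $G$, and let $Y\in T_+$ be the maximizer in the definition of $V(z)$. For small $t\ge0$ the matrix $A-t\,x\otimes x$ is allowed in the definition of $\Phi$. So the derivative of $F(S,A-t\,x\otimes x)$ at $t=0$ is non-negative, that is,
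\[
n\kappa\,\E\ip xY^2\le\tfrac12\E\ip{A^{-1}x}z^2.
\]
By (H) and (\ref{eq:small}) the right side is at most $L$. Hence $n\,\E s(Y)\le\sqrt{nL/\kappa}=\gamma$. The convex function $t\mapsto F(S-ts,A)$ has derivative $-n\,\E s(Y)$ at $0$, so
\begin{equation}\label{eq:minus}
F(S-s,A)\ge\Phi-\gamma.
\end{equation}

{\em Step 4: adding $s$.} For finite families of reals $(\alpha_y)$ and $(\beta_y)$,
\[
\max_y(\alpha_y+|\beta_y|)+\max_y(\alpha_y-|\beta_y|)\le\max_y(\alpha_y+\beta_y)+\max_y(\alpha_y-\beta_y),
\]
because $|\beta_y|-|\beta_{y'}|\le|\beta_y-\beta_{y'}|$. This is the basic step of the contraction principle \cite[Theorem 4.12]{lt}. (For the passage from random signs to all signs in the construction of $\ell_\infty^m$, compare Talagrand \cite{t1}.) Taking $\alpha_y=\ip{z+\e G}y+S'(y)$ and $\beta_y=\ip xy$, we get
\[
V_{S'+s}(z)+V_{S'-s}(z)\le V(z+x)+V(z-x)\quad\mbox{for all }z.
\]
The Cauchy--Schwarz inequality now gives
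\[
F(S+s,A)+F(S-s,A)\le2\Psi(x).
\]
By (\ref{eq:avg}) and (\ref{eq:minus}), $\Phi(S+s)\le F(S+s,A)\le\Phi+2L+3\gamma$. This proves the claim and the proposition.
\endpf

\section{Remarks}

\begin{re}\label{re:upper}
The exponent $1/2$ in Theorem \ref{thm:main} is optimal. If $2n\le N\le e^n$, there is an $n$-dimensional subspace of $\ell_\infty^N$ in which every $2$-isomorphic copy of $\ell_\infty^m$ has
\[
m\le\sqrt{n/\log N}\;e^{C\sqrt{\log n}}.
\]
\end{re}

The example extends the bound $m\le C\sqrt n$ of \cite{fj} to large $N$. By Kashin's theorem \cite{k}, there is an $n$-dimensional subspace $E\subset\R^{2n}$ on which $\|x\|_1\ge c\sqrt n\,|x|$. Put
\[
s=\max\Big\{1,\Big\lfloor\frac{\log N}{\log(10n)}\Big\rfloor\Big\},\qquad q=3+\sqrt{\log n},
\]
and give $E$ the norm
\[
\|x\|=\max_{\#J\le s}\Big(\sum_{l\in J}|x(l)|^q\Big)^{1/q}.
\]
This space $2$-embeds into $\ell_\infty^N$. For $s=1$ it is a subspace of $\ell_\infty^{2n}$. For $s>1$ we use $5^s$ functionals for each set $J$ of size $s$, and $\binom{2n}s5^s\le(10n)^s\le N$. It is therefore enough to bound the length $m$ of a $(1,4)$-system $x_1,\dots,x_m$ in $E$.

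We have $\sum_i|x_i(l)|\le4$ for each $l$, so $\sum_i\|x_i\|_1\le8n$. Hence at least $m/2$ of the vectors satisfy $|x_i|\le\rho:=16\sqrt n/(cm)$. For these vectors let $J_i=\{l:|x_i(l)|>\tau\}$, where $\tau=(2\rho^2)^{-1/(q-2)}$. Then
\[
\#J_i\le\rho^2/\tau^2\le(2\rho^2)^{q/(q-2)},\qquad
\sum_{l\in J_i}|x_i(l)|^q\ge1-\tau^{q-2}\rho^2=\tfrac12.
\]
Let $r=\lfloor2\cdot4^q\rfloor+1$, and suppose that $m\ge2r$ and $r(2\rho^2)^{q/(q-2)}\le s$. Take $r$ of these vectors and let $J$ be the union of their sets $J_i$. Then $\#J\le s$, and summing over the chosen vectors,
\[
4^q\ge\E\sum_{l\in J}\Big|\sum_i\xi_ix_i(l)\Big|^q\ge\sum_{l\in J}\sum_i|x_i(l)|^q\ge r/2>4^q,
\]
which is absurd. So either $m<2r$, or $2\rho^2>s^{1-2/q}/r$, in which case $m\le C\sqrt{nr/s}\;s^{1/q}$. Both $r$ and $s^{1/q}$ are at most $e^{C\sqrt{\log n}}$, and $n/s\le2k\log(10n)$. The stated bound follows.

\begin{re}\label{re:blocks}
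The condition $n/\log N\to\infty$ is necessary, and Theorem \ref{thm:cotype} is optimal up to the logarithmic factor.
\end{re}

For $d\ge\log r$ the space $\ell_\infty^r(\ell_2^d)$ has dimension $n=rd$ and $2$-embeds into $\ell_\infty^N$ with $N=r5^d$, so that $r/3\le k\le r$. If $x_i^{(j)}$ denotes the $j$-th block of $x_i$, then
\[
\sum_i\|x_i\|^q\le\sum_{j=1}^r\Big(\sum_i|x_i^{(j)}|^2\Big)^{q/2}\le r\Big(\E\Big\|\sum_i\xi_ix_i\Big\|^2\Big)^{q/2}.
\]
Thus its image $X$ in $\ell_\infty^N$ has $C_q(X)\le Ck^{1/q}$. Taking $q=2$, a $2$-isomorphic copy of $\ell_\infty^m$ in $X$ has $m\le Ck$.

\begin{re}
The lower order factors remain undetermined.
\end{re}

Let $m(n,N)$ be the largest $m$ such that every $n$-dimensional subspace of $\ell_\infty^N$ contains a $2$-isomorphic copy of $\ell_\infty^m$. Theorem \ref{thm:main} and Remark \ref{re:upper} give
\[
m(n,N)=\sqrt{n/\log N}\;n^{o(1)}
\]
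uniformly for $2n\le N\le e^n$. In this range, therefore, $m(n,N)=k^{1/2+o(1)}$ whenever $n\ge(\log N)^{1+\delta}$ for a fixed $\delta>0$. We do not know whether the factor $\Lambda$ can be removed from Theorem \ref{thm:main}, or the logarithm from Theorem \ref{thm:cotype}. In both proofs these factors come from the $K$-convexity constant in Lemma \ref{lm:red}. Also, when $k$ is fixed and $n\to\infty$, our best upper bound is the one in Remark \ref{re:blocks}, and in that regime the answer may be closer to $k$ than to $\sqrt k$.

\end{document}
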